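# Relaxation of the Two Dimensional Kicked Navier-Stokes Equations, Uniformly in the Reynolds Number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two dimensional periodic flows with even vorticity, driven by smooth random kicks and damped only by viscosity. The law of the solution is shown to converge in total variation to the stationary state, at an exponential rate independent of the Reynolds number $R$. The mechanism is nonlinear: a fixed ball of initial data becomes almost parallel in one viscous time, however large $R$ is.

## 1 Introduction

At fixed viscosity, randomly forced two dimensional flow has a unique and exponentially attracting stationary state under rather general conditions. See [15, 4] for kicks and [9, 5, 12] for white noise. The rates given by these proofs deteriorate very quickly with the Reynolds number. Bricmont, Kupiainen and Lefevere [3] anticipated this. They expected that an argument relying on the noise alone would give a superexponential relaxation time, and that the true relaxation is much faster because of the nonlinear term.

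Here we prove such a statement for a class of kicked flows, with the best possible dependence on $R$.

Take a torus of side $2\pi L$ and viscosity $\nu$, and use $L$ and $L^2/\nu$ as units of length and time. The vorticity $\omega(t,x,y)$ on $(\mathbf R/2\pi\mathbf Z)^2$ then obeys

$$\partial_t\omega+\mathbf u\cdot\nabla\omega-\Delta\omega=\sqrt R\,\sum_{n\ge1}\eta_n\,\delta(t-nT),\tag{1}$$

where $\mathbf u=(\partial_y\psi,-\partial_x\psi)$ and $-\Delta\psi=\omega$. The period $T>0$ is arbitrary but fixed. As in [3], $R$ measures the enstrophy injection rate. The vorticity is of order $\sqrt R$, so about $\sqrt R$ turnover times separate two kicks.

We work in the space $H$ of real $L^2$ vorticities that have zero mean and are even, $\omega(-x,-y)=\omega(x,y)$. This space is preserved by the Navier-Stokes flow. Integrals over the torus are normalized, $\|\cdot\|$ is the $L^2$ norm, and $\|\omega\|_s^2=\sum|\mathbf k|^{2s}|\omega_{\mathbf k}|^2$. The kicks are

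$$\eta_n=\sum_{\mathbf k}b_{\mathbf k}\,\xi_{\mathbf k,n}\sqrt2\cos(\mathbf k\cdot\mathbf x),$$

with one $\mathbf k$ taken from each pair $\pm\mathbf k\ne0$. The $\xi_{\mathbf k,n}$ are independent and identically distributed, with finite variance. Their density is assumed to have bounded variation, and its support to contain $[-1,1]$. The amplitudes satisfy, for some $b>0$,

$$\sum_{\mathbf k} b_{\mathbf k}^2<\infty,\qquad b_{\mathbf k}\ge b\,e^{-|\mathbf k|^{1/500}}.\tag{2}$$

Thus the kicks may be Gaussian or bounded, and they may be $C^\infty$ in space. The values $\omega_n$ just after the kicks form a Markov chain on $H$.

**Theorem.** *There are constants $C,m>0$, depending on $T$ and on the law of $\eta_1$ but not on $R$, such that the following holds. For every $R>0$ the chain has a unique stationary measure $\mu_R$ on $H$, and for all $\omega_0\in H$ and $n\ge0$,*

$$\sup_{E}\big|\mathrm{Prob}\{\omega_n\in E\}-\mu_R(E)\big|\le C\Big(1+\frac{\|\omega_0\|}{\sqrt R}\Big)e^{-mn},\tag{3}$$

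*where $E$ runs over the Borel subsets of $H$.*

**Remark.** The relaxation time is therefore at most a fixed multiple of $L^2/\nu$. This order cannot be improved, because a large multiple of $\cos y$ loses its energy only at the viscous rate. No attempt is made to optimize the small exponents appearing in (2) and below. The letters $C$ and $c$ denote positive constants that may depend on $T$, but never on $R$.

Two comments are in order. The first is about earlier work. A spectral gap of the order of the viscosity was obtained by Bedrossian and Liss [2] for finite dimensional systems such as Galerkin truncations, with constants depending on the truncation. I am not aware of a published bound of this kind for the untruncated equation without friction.

Our proof uses enhanced dissipation near a parallel flow. That phenomenon is known near the Kolmogorov flow for perturbations whose relative size tends to zero with the viscosity [16, 18], up to size $\nu^{1/3}$ in $H^3$ [6]. A kick lands in such a set with vanishing probability, so we need a neighbourhood of fixed size. A fixed $L^2$ neighbourhood of a parallel flow can contain non-parallel steady Euler flows [17, 8], which are not damped at the enhanced rate. We show that any such structure nevertheless disappears in a bounded viscous time, because the time needed to halve it is a positive power of its size.

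Three ideas are borrowed:

- Arnold's energy-Casimir functional [1], which was used in a viscous problem by Gallay and Šverák [11];
- the principle that the absence of $H^1$ eigenfunctions enhances dissipation [7, 16];
- an identity of Howard [14].

The second comment is about what is not proved. The Theorem falls short of the problem raised in [3] in three ways:

- The force consists of kicks rather than white noise. We use the quiet interval between two kicks.
- Condition (2) excludes analytic forces, and in particular forces with finitely many modes.
- The flow is even. This is needed in Section 3, where the stream function of a parallel flow has to be a single valued function of its vorticity.

The cascade regimes discussed in [3] are not addressed.

## 2 Transition probabilities

Set $w=\omega/\sqrt R$ and $A=\sqrt R$. Between kicks,

$$\partial_tw+A\,\mathbf u\cdot\nabla w=\Delta w,\tag{4}$$

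where from now on $\mathbf u$ and $\psi$ are the velocity and the stream function of $w$. Let $S_A$ be the time $T$ map of (4). The chain becomes $w_n=S_A(w_{n-1})+\eta_n$, and we call its transition probability $P$. The enstrophy balance gives

$$\|S_A(w)\|\le e^{-T}\|w\|.\tag{5}$$

A solution of the heat equation that depends only on $y$ solves (4) for every $A$. We single out

$$W_*(t,y)=e^{-t}\cos y-\varepsilon e^{-9t}\cos3y,$$

where $\varepsilon>0$ is a small number fixed in Lemma 1. The Theorem rests on the following deterministic statement.

**Proposition.** *There is $z_0>0$ such that, for all $A>0$, all $0<z\le z_0$ and all $w\in H$ with $\|w-W_*(0)\|\le z$,*

$$\big|\big(S_A(w)-W_*(T)\big)_{\mathbf k}\big|\le C\sqrt z\,\exp\big(-c|\mathbf k|^{1/401}\big).\tag{6}$$

*Moreover, $S_A(w)$ is within $L^2$ distance $Cz\exp(-cA^{1/200})$ of a function of $y$ alone. The constants $z_0,C,c$ do not depend on $A$.*

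Write $\|\cdot\|_{TV}$ for the distance appearing in (3).

**Corollary.** *There is a ball $\mathcal B\subset H$, independent of $R$ and centered at a point of the support of $\eta_1$, such that*

$$\|P(w,\cdot)-P(w',\cdot)\|_{TV}\le\tfrac12\qquad\text{for all }w,w'\in\mathcal B.\tag{7}$$

**Proof.** For small $a\ge0$, the point $aW_*(0)$ belongs to the support of $\eta_1$. Indeed, finitely many coordinates can be prescribed approximately with positive probability, and the independent tail is small by Chebyshev's inequality. Fix such an $a>0$, and let $\mathcal B$ be the ball with center $aW_*(0)$ and radius $az$.

Since $S_A(aw)=aS_{aA}(w)$, the Fourier coefficients of $h=S_A(w)-S_A(w')$ are bounded by the right side of (6). A density of bounded variation is at $L^1$ distance at most $C|s|$ from its translate by $s$. Coupling the coordinates of the kick one by one and using (2), we bound the left side of (7) by

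$$C\sum_{\mathbf k}|h_{\mathbf k}|/b_{\mathbf k}\le C\sqrt z.$$

It remains to take $z$ small. $\square$

**Proof of the Theorem.** We follow the proof of Harris' theorem in [13], keeping track of the constants. Let $K=\mathbf E\|\eta_1\|/(1-e^{-T})$. By (5),

$$\mathbf E\|w_n\|\le e^{-nT}\|w_0\|+K.\tag{8}$$

Choose $n_0$ and $\delta>0$ so that $e^{-n_0T}\le\frac14$ and so that $8Ke^{-n_0T}+\delta/(1-e^{-T})$ is smaller than the radius of $\mathcal B$.

Consider the event that the first $n_0-1$ kicks have norm at most $\delta$, and that the next one is within $\delta$ of the center of $\mathcal B$. Its probability $p_0$ is positive and independent of $R$. On this event, $\|w_0\|\le8K$ implies $w_{n_0}\in\mathcal B$, by (5). Put $Q=P^{n_0+1}$ and $\alpha=p_0/2$. The Corollary gives

$$\|Q(w,\cdot)-Q(w',\cdot)\|_{TV}\le1-\alpha\qquad\text{if }\|w\|,\|w'\|\le8K.$$

Let $\gamma=\alpha/(8K)$ and $\|\mu\|_\gamma=\int(\frac12+\gamma\|w\|)\,d|\mu|$. With $s=\|w\|+\|w'\|$, (8) yields

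$$\|Q(w,\cdot)-Q(w',\cdot)\|_\gamma\le\|Q(w,\cdot)-Q(w',\cdot)\|_{TV}+\gamma(s/4+2K).$$

The right side is at most $1-\alpha/2$ when $s\le8K$, and at most $1+\gamma s/2$ when $s>8K$. In both cases it is at most $\vartheta(1+\gamma s)$, where $\vartheta=(1+\alpha/2)/(1+\alpha)<1$.

Let $\mu$ be a signed measure of total mass zero. Integrating this bound against the product of the positive and negative parts of $\mu$, we get $\|\mu Q\|_\gamma\le\vartheta\|\mu\|_\gamma$. Since $P$ does not increase total variation distances,

$$\|P^n(w,\cdot)-P^n(w',\cdot)\|_{TV}\le C(1+\|w\|+\|w'\|)e^{-mn},\tag{9}$$

with $C$ and $m$ independent of $R$.

Integrate (9) in $w'$ against $P(w,\cdot)$ and sum over $n$. This shows that $P^n(w,\cdot)$ converges in total variation at the rate (3). The limit is stationary, and by (9) it does not depend on $w$. By dominated convergence, every stationary measure equals this limit. $\square$

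## 3 Stability bounds

For $W=\sum_{j\ge1}W_j\cos jy$, put

$$|W|_*=\sum_jj^4|W_j|,\qquad\Psi=\sum_jj^{-2}W_j\cos jy,\qquad U=\Psi'.$$

The velocity of $W$ is $(U,0)$, and $W'=-U''$. We call such a $W$ a *reference flow* on $[t_0,T]\subset[0,T]$ if

$$\partial_tW=W''\quad\text{and}\quad|W(t_0)-W_*(t_0)|_*\le\rho.$$

The last inequality then holds at all later times as well. All constants below are uniform over reference flows.

**Lemma 1.** *If $\varepsilon$ and then $\rho$ are chosen small, every reference flow has the following properties.*

*(a) $W'=\beta U$, where $\frac12\le\beta\le2$ and $|\beta'|\le C$. Moreover $1/\beta=q(t,W)$, for a function $q:[t_0,T]\times\mathbf R\to[\frac12,2]$ with Lipschitz constant at most $C$.*

*(b) For all $\sigma\in\mathbf R$ and $s>0$, the set $\{y:|U-\sigma|\le s\}$ has measure at most $C\sqrt s$.*

*(c) There is $c_0>0$ such that, for all complex $\varphi\in H^1$ orthogonal to $1$ and to $\sin y$,*

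$$\int\beta|\varphi|^2\le(1-c_0)\|\varphi\|_1^2.\tag{10}$$

**Proof.** (a) The function $\cos jy$ is a Chebyshev polynomial in $X=\cos y$. On $[-1,1]$, its first and second $X$ derivatives are bounded by $j^2$ and $j^4$. Hence

$$W=\mathcal W(t,X),\qquad\Psi=\mathcal P(t,X),$$

where $\mathcal W$, $\mathcal W_X$ and $\mathcal P_X$ are uniformly Lipschitz in $(t,X)$. Both $e^t\mathcal W_X$ and $e^t\mathcal P_X$ are close to $1$. Set $\beta=\mathcal W_X/\mathcal P_X$.

Let $X(t,\cdot)$ be the inverse of $\mathcal W(t,\cdot)$, extended by the constants $\pm1$ outside the range of $\mathcal W(t,\cdot)$. It is uniformly Lipschitz in both variables. We may therefore take $q(t,s)=(\mathcal P_X/\mathcal W_X)(t,X(t,s))$.

(b) The function $e^tU$ is $C^2$ close to $-\sin y$. So the circle splits into four arcs, on each of which either $|U'|\ge c$ or $|U''|\ge c$. On each arc the bound is elementary.

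(c) First take $W=W_*$. With $\varepsilon_t=\varepsilon e^{-8t}$ and $h=1+2\cos2y$,

$$\beta=\frac{1-3\varepsilon_th}{1-\varepsilon_th/3}=1-\tfrac83\varepsilon_th+O(\varepsilon_t^2).$$

Write $\varphi=\varphi_1+\varphi_2$, where $\varphi_1$ lies in the span of $\cos x,\sin x,\cos y$, and $\varphi_2$ has only modes with $|\mathbf k|^2\ge2$. A direct computation gives $\int h|\varphi_1|^2\ge\|\varphi_1\|^2$. Thus, for small $\varepsilon$,

$$\|\varphi\|_1^2-\int\beta|\varphi|^2\ge\tfrac12\|\varphi_2\|_1^2+\tfrac83\varepsilon_t\|\varphi_1\|^2-C\varepsilon_t\|\varphi_2\|\,\|\varphi\|-C\varepsilon_t^2\|\varphi\|^2\ge\varepsilon_T\|\varphi\|_1^2.$$

Passing to a general reference flow changes $\beta$ by at most $C\rho$. For small $\rho$ we obtain (10) with $c_0=\varepsilon_T/2$. $\square$

The role of the term $\cos3y$ in $W_*$ is to make $c_0$ positive. It would vanish for $\cos y$ alone.

Now let $w$ solve (4) in $H$. Recall that $w$ is continuous in $L^2$ and smooth for $t>0$. Given a reference flow $W$, we write

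$$\theta=w-W,\qquad\varphi=(-\Delta)^{-1}\theta,\qquad\mathbf v=(\partial_y\varphi,-\partial_x\varphi).$$

**Lemma 2.** *There is $z_1>0$ such that, for every $A$, the bound $\|\theta(t_0)\|\le z\le z_1$ implies*

$$\sup_{t_0\le t\le T}\|\theta(t)\|^2+\int_{t_0}^T\|\theta\|_1^2\,dt\le Cz^2.\tag{11}$$

**Proof.** Define

$$B(t,y,s)=\int_0^s(s-r)\,q\big(t,W(t,y)+r\big)\,dr,\qquad\mathcal H(t)=\int B(t,y,\theta)-\tfrac12\|\varphi\|_1^2.$$

Then $s^2/4\le B\le s^2$, and the Lipschitz constant of $B$ in $t$ is at most $Cs^2$.

We first show that $\mathcal H$ is comparable to $\|\theta\|^2$. For real $a$, the maximum over $s$ of $as-B$ is attained at some $|s|\le2|a|$. There $B=s^2/(2\beta)+O(|a|^3)$. Hence, for all $a$ and $s$,

$$B(t,y,s)\ge as-\tfrac12\beta a^2-C|a|^3.$$

Take $s=\theta$ and $a=\varphi$, and integrate. Since $\varphi$ is even, (10) applies. Also $\|\varphi\|_\infty\le C\|\theta\|$. For small $\|\theta\|$ we get

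$$\int B\ge\tfrac12(1+c_0/2)\|\varphi\|_1^2.$$

So $\mathcal H\ge c\int B$, and

$$c\|\theta\|^2\le\mathcal H\le\|\theta\|^2\tag{12}$$

whenever $\|\theta\|$ is below a fixed constant.

Next we differentiate $\mathcal H$. At a fixed time, let $g$ be a primitive of $q(t,\cdot)$. By Lemma 1(a) we can normalize it so that $g(W)=\Psi$. The derivative of $\mathcal H$ with respect to $\theta$ is then

$$g(w)-g(W)-\varphi=g(w)-\psi.$$

We have $\partial_t\theta=\Delta\theta-A\,\mathbf u\cdot\nabla w$, and both $g(w)$ and $\psi$ are orthogonal to $\mathbf u\cdot\nabla w$. The term containing $A$ therefore drops out. For the viscous term we use

$$\nabla\big(g(w)-g(W)\big)=q(t,w)\nabla\theta+\big(q(t,w)-q(t,W)\big)\nabla W.$$

For almost every $t$ this gives

$$\frac{d\mathcal H}{dt}\le-\tfrac12\|\theta\|_1^2+C\|\theta\|\,\|\theta\|_1+C\|\theta\|^2\le-\tfrac14\|\theta\|_1^2+C\|\theta\|^2.$$

Gronwall's inequality yields (11) for as long as (12) applies. If $z_1$ is small, continuity shows that (12) applies up to time $T$. $\square$

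## 4 Proof of the Proposition

We shall correct the reference flow repeatedly. Each correction halves $\theta$, and the times needed for successive corrections decrease geometrically until they reach $A^{-1/200}$. About $A^{1/200}$ corrections then fit into one period. The remainder is so small that even a crude bound on the dissipation scale gives (6). The two ingredients are as follows.

**Lemma 3.** *There is $\kappa_0>0$ with the following property. Let $W$ be a reference flow on $[t_0,T]$, and let $\|\theta(t_0)\|\le z$ with $z>0$. Put*

$$\kappa=\max(z,A^{-1/2}),\qquad\tau=\kappa^{1/100},$$

*and suppose that $\kappa\le\kappa_0$ and $t_0+\tau\le T$. Then there are a time $t_1\in[t_0,t_0+\tau]$ and an even trigonometric polynomial $V(y)$ of zero mean such that*

$$|V|_*\le\sqrt z,\qquad\|\theta(t_1)-V\|\le z/2.$$

**Lemma 4.** *If $\|w(0)\|\le2$, then $|w_{\mathbf k}(T)|\le C\exp\big(-c|\mathbf k|/(1+A)^2\big)$.*

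**Proof of the Proposition.** Let $J=\lfloor\frac T4A^{1/200}\rfloor$ if $A^{-1/2}\le\kappa_0$, and $J=0$ otherwise. Start at time $0$ with the reference flow $W_*$. Apply Lemma 3 successively, with $z$ replaced by $2^{-i}z$ for $i=0,\dots,J-1$. After each application, restart at time $t_1$ with the solution of the heat equation whose initial value is $W(t_1)+V$.

If $z_0$ is small, the total time used is at most

$$\sum_{i\ge0}(2^{-i}z)^{1/100}+JA^{-1/200}\le T/2.$$

The corrections add up to at most $4\sqrt z\le\rho$ in the norm $|\cdot|_*$. Every step is thus legitimate.

Let $W$ be the last reference flow. It evolves by the heat equation throughout $[T/2,T]$, so

$$\big|\big(W(T)-W_*(T)\big)_j\big|\le4\sqrt z\,e^{-j^2T/2}.\tag{13}$$

Put $a=1+A$. Lemma 2, applied from the last restart, gives

$$\|\theta(T)\|\le C2^{-J}z\le Cz\,e^{-ca^{1/200}}.\tag{14}$$

This is the last assertion of the Proposition.

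By Lemma 4 and (13), we also have $|\theta_{\mathbf k}(T)|\le Ce^{-c|\mathbf k|/a^2}$. The geometric mean of this bound and (14) is

$$|\theta_{\mathbf k}(T)|\le C\sqrt z\,\exp\big(-c(a^{1/200}+|\mathbf k|/a^2)\big).$$

Comparing $a$ with $|\mathbf k|^{200/401}$, one sees that $a^{1/200}+|\mathbf k|/a^2\ge|\mathbf k|^{1/401}$. Together with (13), this proves (6). $\square$

**Proof of Lemma 3.** The perturbation satisfies

$$A^{-1}\partial_t\theta+\mathcal L(t)\theta=A^{-1}\Delta\theta-\nabla\cdot(\mathbf v\theta),\qquad\mathcal L\theta=U\partial_x\theta-W'\partial_x\varphi.\tag{15}$$

Let $\Pi_N$ be the projection on the modes $\mathbf k=(0,j)$ with $|j|\le N$. Note that $\Pi_N\mathcal L=\mathcal L\Pi_N=0$. We need a quantitative form of the statement that $\mathcal L$ has no $H^1$ eigenfunctions other than parallel flows.

**Lemma 5.** *Let $\mathcal L$ be the operator in (15) at a fixed time. For $N\ge1$, $\lambda\in\mathbf R$ and every complex $\theta\in H^1$ with $\Pi_N\theta=0$,*

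$$\|\theta\|^2\le CN^{-1/5}\|\theta\|_1^2+CN^{10}\|(\mathcal L-i\lambda)\theta\|_{-3}^2.\tag{16}$$

Assume this for the moment, and take $N=\kappa^{-1/10}$. The interval $[t_0,t_0+\tau]$ contains at least $\tau/(2\kappa)$ non-overlapping intervals of length $\kappa$. By (11), one of them, say $I=[t',t'+\kappa]$, satisfies

$$\int_I\|\theta\|_1^2\,dt\le Cz^2\kappa/\tau.\tag{17}$$

Define

$$\Theta(t)=\sin\big(\pi(t-t')/\kappa\big)\,(1-\Pi_N)\theta(t)\quad\text{for }t\in I,$$

and $\Theta=0$ outside $I$. We claim that, on $I$,

$$\big\|\big(A^{-1}\partial_t+\mathcal L(t')\big)\Theta\big\|_{-3}\le Cz\Big(\frac1{A\kappa}+\frac1A+z+\kappa\Big)\le Cz\kappa.\tag{18}$$

Indeed, $\|\theta\|\le Cz$ by (11), and the four terms arise as follows.

- The first comes from differentiating the cutoff.
- The second comes from the viscous term in (15).
- The third follows from $\|\nabla\cdot(\mathbf v\theta)\|_{-3}\le C\|\mathbf v\theta\|_{L^1}\le C\|\theta\|^2$.
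- The fourth bounds $(\mathcal L(t)-\mathcal L(t'))\theta$, since $\partial_tU$ and $\partial_tW'$ are uniformly bounded.

The last inequality in (18) uses $z\le\kappa$ and $A^{-1}\le\kappa^2$.

Take the Fourier transform of $\Theta$ in time, and apply (16) at each frequency. By Plancherel's theorem, (17) and (18),

$$\int_I\|\Theta\|^2dt\le CN^{-1/5}z^2\kappa/\tau+CN^{10}z^2\kappa^3=Cz^2\kappa\,(\kappa^{1/100}+\kappa).$$

The square of the cutoff has integral $\kappa/2$. So there is $t_1\in I$ at which

$$\|(1-\Pi_N)\theta(t_1)\|^2\le Cz^2\kappa^{1/100}.$$

Let $V=\Pi_N\theta(t_1)$. It is even and has zero mean. Since $N\le z^{-1/10}$,

$$|V|_*\le CN^{9/2}z\le Cz^{11/20}.$$

Both claims follow when $\kappa_0$ is small. $\square$

**Proof of Lemma 5.** The operator $\mathcal L$ commutes with translations in $x$. It is therefore enough to treat functions $\theta(y)e^{ipx}$, with constants independent of $p$. If $p=0$ or $|p|>N$, then $\|\theta\|\le\|\theta\|_1/N$ and (16) holds.

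Let $1\le|p|\le N$ and $\sigma=\lambda/p$. We suppress the factor $e^{ipx}$, so that

$$\langle\theta,\chi\rangle_1=\int\big(\theta'\bar\chi'+p^2\theta\bar\chi\big),\qquad\varphi=(p^2-\partial_y^2)^{-1}\theta.$$

On this mode $\mathcal L-i\lambda=ipM$, where

$$M\theta=(U-\sigma)\theta-\beta U\varphi.$$

We first prove that, with $f=M\theta$ and any $0<s\le1$,

$$\|\theta\|^2\le C\sqrt s\,\|\theta\|_1^2+Cs^{-2}\|f\|_1\|\theta\|_1.\tag{19}$$

If $|\sigma|$ exceeds a large constant, then $\|\theta\|\le\|f\|$, which gives (19). We may thus assume $|\sigma|\le C$. Set

$$\zeta=\theta/\beta-\varphi,\qquad\chi=(U-\sigma)\zeta.$$

By Lemma 1(a), $\|\zeta\|_1+\|\chi\|_1\le C\|\theta\|_1$. The definition of $f$ and the relation $U''=-\beta U$ give

$$\chi=\sigma\varphi+f/\beta,\qquad U''\zeta=-f-\sigma\theta.\tag{20}$$

Expanding $|\chi'|^2$ and integrating the cross term by parts, we obtain Howard's identity

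$$\int(U-\sigma)^2\big(|\zeta'|^2+p^2|\zeta|^2\big)=\langle\chi,\chi\rangle_1+\langle U''\zeta,\chi\rangle.$$

Insert (20) in the first argument of each product on the right. Since $\langle\varphi,\chi\rangle_1=\langle\theta,\chi\rangle$, the terms proportional to $\sigma$ cancel, and what remains is $\langle f/\beta,\chi\rangle_1-\langle f,\chi\rangle$. The left side is at least $\|\chi\|^2$. Hence

$$\|\chi\|^2\le C\|f\|_1\|\theta\|_1.$$

Split the circle according to whether $|U-\sigma|>s$ or not. Lemma 1(b) and the one dimensional Sobolev inequality give

$$\|\zeta\|^2\le s^{-2}\|\chi\|^2+C\sqrt s\,\|\zeta\|_\infty^2\le Cs^{-2}\|f\|_1\|\theta\|_1+C\sqrt s\,\|\theta\|_1^2.$$

Finally, by (10),

$$c_0\|\varphi\|_1^2\le\langle\theta-\beta\varphi,\varphi\rangle=\langle\beta\zeta,\varphi\rangle.$$

So $\|\varphi\|\le C\|\zeta\|$, and $\|\theta\|=\|\beta(\zeta+\varphi)\|\le C\|\zeta\|$. This proves (19).

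It remains to weaken the norm of $f$. Let $F$ multiply the $j$-th Fourier coefficient in $y$ by $(1-|j|/N)_+$. This symbol has Lipschitz constant $1/N$. Young's inequality then gives, for any function $h(y)$ with Fourier coefficients $h_j$,

$$\|[h,F]\theta\|_1\le\frac CN\Big(\sum_jj^2|h_j|\Big)\|\theta\|_1.$$

For $h=U$ and $h=W'=\beta U$, the sum is at most $C|W|_*$. Moreover $F$ commutes with $(p^2-\partial_y^2)^{-1}$, and $|p|\le N$. It follows that

$$\|MF\theta\|_1\le CN^4\|M\theta\|_{-3}+CN^{-1}\|\theta\|_1.$$

Apply (19) to $F\theta$ with $s=N^{-2/5}$, and use $\|\theta-F\theta\|\le\|\theta\|_1/N$. The result is

$$\|\theta\|^2\le CN^{-1/5}\|\theta\|_1^2+CN^{24/5}\|M\theta\|_{-3}\|\theta\|_1\le CN^{-1/5}\|\theta\|_1^2+CN^{49/5}\|M\theta\|_{-3}^2.$$

Since $|p|\ge1$, this implies (16). $\square$

**Proof of Lemma 4.** This is a standard estimate, by the method of Foias and Temam [10]. The computation below is justified by Galerkin approximation.

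Let $\delta=c_1(1+A)^{-2}$, with $c_1$ small. On $[T-\delta^2,T]$, set

$$\tilde w_{\mathbf k}(t)=e^{(t-T+\delta^2)|\mathbf k|/\delta}\,w_{\mathbf k}(t),\qquad Y=\|\tilde w\|^2.$$

Initially $Y\le4$. Write the nonlinear term as $A\nabla\cdot(\mathbf uw)$, and use the triangle inequality in the exponent. Its contribution to $Y'$ is then at most

$$CA\,\|\tilde w\|_1\|\tilde w\|\sum_{\mathbf k}\frac{|\tilde w_{\mathbf k}|}{|\mathbf k|}\le CA\,\|\tilde w\|_1\|\tilde w\|\,\|\tilde w\|_{1/2}\le CA\,\|\tilde w\|_1^{3/2}Y^{3/4}.$$

Therefore

$$Y'\le2\delta^{-1}\|\tilde w\|_1Y^{1/2}-2\|\tilde w\|_1^2+CA\|\tilde w\|_1^{3/2}Y^{3/4}\le\delta^{-2}Y+CA^4Y^3.$$

If $c_1$ is small, the right side is at most $2\delta^{-2}Y$ as long as $Y\le40$. Hence $Y\le4e^2<40$ on the whole interval. At time $T$ this gives $|w_{\mathbf k}(T)|\le Ce^{-\delta|\mathbf k|}$. $\square$
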